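\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Real}{Re}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Subvarieties of small codimension as zero loci]{Smooth subvarieties of small codimension as zero loci of vector bundles}
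\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Serre correspondence in arbitrary codimension for smooth complex projective varieties whose dimension is large compared with the codimension. If the normal bundle is not far from semistable, the variety is the zero locus of a section of a vector bundle on a Zariski neighborhood. Without any hypothesis on the normal bundle, it is an iterated zero locus, provided its degree is at most exponential in the dimension.
\par
As an application, we reduce Hartshorne's complete intersection conjecture for these varieties to the splitting of vector bundles. We prove the conjecture in an exponential range of degrees when the Chern roots of the normal bundle are separated.
\end{abstract}
\maketitle

\section*{Introduction}

Throughout this paper, $X\subset\PP^n$ is a smooth connected closed subvariety over $\CC$ of codimension $c\ge2$ and dimension $d=n-c$, with $n\ge 4c$. We write $N$ for its normal bundle and $H$ for the hyperplane class or any pullback of it. The \textit{slope} of a torsion-free sheaf $\cF$ on $X$ is $c_1(\cF)H^{d-1}/(\rank\cF\cdot H^d)$. Let
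\[
\mu_1\le\mu_2\le\cdots\le\mu_c
\]
be the slopes of the Harder--Narasimhan factors of $N$, each repeated according to its rank. Since $N(-1)$ is globally generated, $\mu_1\ge1$.

By the theorems of Barth and Larsen \cite{Ba,Lar}, $\Pic X=\mathbb ZH$ and $H^{2i}(X,\CC)=\CC H^i$ for $i\le c$. Hence $c(N)=\prod_{i=1}^c(1+\alpha_iH)$ for some complex numbers $\alpha_i$, the \textit{Chern roots} of $N$. We order them so that $|\alpha_1|\le\cdots\le|\alpha_c|$. The self-intersection formula gives $\alpha_1\cdots\alpha_c=\deg X$. For a complete intersection, both the $\mu_i$ and the $\alpha_i$ are the degrees of the equations.

\par\vspace{2mm}
Terai and Yoshida \cite{TY} showed that a connected, locally complete intersection simplicial complex of dimension at least two is a complete intersection. This is a monomial counterpart of Hartshorne's conjecture \cite{Ha} that $X$ is a complete intersection whenever $n>3c$. A companion conjecture predicts that vector bundles of small rank on $\PP^n$ split into line bundles. For $c=2$ the two problems are linked by Serre's construction, which presents $X$ as the zero locus of a section of a bundle of rank two. As far as we know, no such construction has been available for $c\ge3$. The closest result is Faltings' theorem \cite{F3} that $X$ is a complete intersection if $N$ splits. Our main results supply a construction in every codimension.

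\begin{introthm}[See also Theorem \ref{Main}]\label{A}
Given $c$ and $\ve>0$, there is an integer $n_0$ with the following property. Suppose that $n\ge n_0$ and $\mu_c\le(2-\ve)\mu_1$, which holds for instance if $N$ is semistable and $\ve\le 1$. Then $X$ is the zero scheme of a section of a vector bundle of rank $c$ on a Zariski open set $U\subset\PP^n$ containing $X$.
\end{introthm}

There is no condition on the degree. The complement of $U$ misses $X$, so it has dimension less than $c$. Thus a general linear subspace $\PP^{n-c}$ lies in $U$, and $X\cap\PP^{n-c}$ comes from a vector bundle on all of $\PP^{n-c}$.

\begin{introthm}\label{B}
Given $c$, there are $n_0$ and $\delta>0$ with the following property. If $n\ge n_0$ and $\deg X\le\exp(\delta n)$, then there are a Zariski open set $U\subset \PP^n$ and smooth closed subvarieties
\[
U=X_0\supset X_1\supset\cdots\supset X_l=X
\]
such that each $X_j$ is the zero scheme of a section of a vector bundle on $X_{j-1}$ of rank $\dim X_{j-1}-\dim X_j$.
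\end{introthm}

These theorems have the following consequences for Hartshorne's conjecture.

\begin{introthm}\label{C}
Fix $c\ge2$.
\begin{enumerate}
\item For any $\lambda$ with $1<\lambda<2$, the following are equivalent$:$
\begin{enumerate}
\item for all large $n$, every vector bundle of rank $c$ on $\PP^n$ splits$;$
\item for all large $n$, every $X$ with $\mu_c\le\lambda\mu_1$ is a complete intersection.
\end{enumerate}
\item Suppose that, for all large $n$, vector bundles of rank at most $c$ split on $\PP^n$ and on its smooth complete intersections of codimension less than $c$. Then, with $\delta$ as in Theorem \ref{B}, every $X$ with $n$ large and $\deg X\le\exp(\delta n)$ is a complete intersection.
\item Given $\ve>0$, there are $n_0$ and $\delta'>0$ such that $X$ is a complete intersection whenever $n\ge n_0$, $\deg X\le\exp(\delta' n)$, and $|\alpha_{i+1}|\ge(1+\ve)|\alpha_i|$ for all $i<c$.
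\end{enumerate}
\end{introthm}

Part (3) is unconditional. For comparison, Hartshorne's conjecture is known when the degree is small relative to $n$; see \cite{BEL,ESS,HS,Ra} and the recent proof of the Barth--Ionescu conjecture \cite{BI}. The explicit ranges there are polynomial in $n$, apart from Ran's criterion in codimension two, in which $d$ lies between the two Chern roots. We do not prove the conjecture in general.

\par\vspace{2mm}
In Section 1, we show that $\alpha_i$ and $\mu_i$ are asymptotically equal for every $X$, and that large gaps between slopes give subbundles. A comparison of the degrees of quotients of $N$ with partial sums of Chern roots also appears in \cite{BI}, for varieties of small degree.

In Section 2, we turn these numerical estimates into the vanishing of cohomology for bundles which need not be negative. The tool is G.~Chen's solution of the $J$-equation \cite{Ch}.

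In Section 3, we extend the pieces of $N$ to formal neighborhoods of $X$ and algebraize them. This general strategy is the one of \cite{F3}; see also \cite{Hal}. In Section 4, we deduce Theorem \ref{C}.

\section{Chern roots and slopes of the normal bundle}

From now on, ``$n$ is large'' means that $n$ exceeds a bound depending only on $c$ and $\ve$. The symbol $o(1)$ denotes a complex number whose absolute value is bounded by a function of $c$ and $n$ that tends to $0$ as $n\to\infty$.

We say that a bundle $\cE$ of rank $R$ on $X$ has \textit{Chern roots} $\beta_1,\dots,\beta_R\in\CC$ if $c(\cE)=\prod(1+\beta_iH)$. Every bundle of rank at most $c$ has Chern roots, and they behave under tensor operations by the usual rules. We write $\PP(\cE)$ for the bundle of one-dimensional quotients and $\xi$ for its tautological class. For real $D$, we call $\cE(D)$ nef if $\xi+DH$ is nef.

The first goal of this section is the following theorem.

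\begin{thm}\label{Roots}
For every $i$ we have $\alpha_i=(1+o(1))\mu_i$.
\end{thm}

We need four lemmas.

\begin{lemma}\label{Sector}
For every $i$ we have $\arg\alpha_i=o(1)$.
\end{lemma}

\begin{proof}
Write $\prod(1+\alpha_iz)=\sum\gamma_iz^i$ and $m=\lfloor d/c\rfloor$. A nonzero minor of order at most $m$ of the Toeplitz matrix $(\gamma_{j-i})$ is a skew Schur polynomial in the $\alpha_i$ of degree at most $mc\le d$. Such a polynomial is a sum of Schur polynomials. These are nonnegative because $N$ is globally generated \cite[Section 8.3]{Laz}.

Schoenberg's theorem \cite{Sc} states that a polynomial of degree $c$ whose Toeplitz minors of order at most $m$ are nonnegative has no nonzero root with $|\arg z|<\pi m/(m+c-1)$. Our roots are the $-1/\alpha_i$. Hence $|\arg\alpha_i|\le\pi(c-1)/(m+c-1)$.
\end{proof}

The next lemma is a form of the counting argument used in algebraicity criteria; compare \cite{Bo}.

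\begin{lemma}\label{Degree}
We have $\deg X\ge\mu_1\cdots\mu_c$.
\end{lemma}

\begin{proof}
Let $Z\subset\PP^n$ be a general complete intersection of $d-1$ hypersurfaces of large degrees, and let $C=X\cap Z$. By \cite{MR}, the Harder--Narasimhan filtration of $N$ restricts to that of $N|_C=N_{C/Z}$. Filtering by the order of vanishing along $C$ gives
\[
h^0(Z,\cO(t))\le\sum_{k\ge0}h^0\bigl(C,(S^kN^*)(t)\bigr).
\]
Tensor products and symmetric powers of semistable bundles on $C$ are semistable. A semistable bundle with degree-to-rank ratio $\lambda$ has no sections if $\lambda<0$, and at most $(\lambda+1)\cdot\rank$ independent sections otherwise. So the right side is at most
\[
\sum_{\substack{b\in\mathbb Z_{\ge0}^c\\ b\cdot\mu\le t}}\bigl((t-b\cdot\mu)\deg C+1\bigr)
=\frac{\deg C}{\mu_1\cdots\mu_c}\cdot\frac{t^{c+1}}{(c+1)!}+O(t^c).
\]
The left side is $\deg Z\cdot t^{c+1}/(c+1)!+O(t^c)$, and $\deg C=\deg X\cdot\deg Z$.
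\end{proof}

The following is a weak form of Tur\'an's first main theorem on power sums \cite{Tu}.

\begin{lemma}\label{Turan}
Let $m>R\ge1$, $\beta>0$ and $0\le\sigma\le\beta$. Suppose that $u_0,\dots,u_m\in\CC$ satisfy a linear recurrence of order at most $R$ whose characteristic roots have absolute value at least $\beta$. If $|u_j|\le A\sigma^j$ for all $j$, then
\[
|u_0|\le A(2m)^R(\sigma/\beta)^{m-R}.
\]
\end{lemma}

\begin{proof}
The numbers $v_i=u_{m-i}/\beta^{m-i}$ satisfy a recurrence with roots $y_1,\dots,y_{R'}$, where $R'\le R$ and $|y_j|\le1$. So the linear form $z^i\mapsto v_i$ on polynomials of degree at most $m$ kills the multiples of $\prod(z-y_j)$. Modulo this product, Newton interpolation gives
\[
z^m\equiv\sum_{i<R'}h_{m-i}(y_1,\dots,y_{i+1})\,(z-y_1)\cdots(z-y_i),
\]
where $h_{m-i}$ is the complete symmetric polynomial. It has $\binom mi\le m^i$ terms. Hence $|u_0|=|v_m|\le\sum_{i<R}(2m)^i\cdot\max_{i<R}|v_i|$, and $|v_i|\le A(\sigma/\beta)^{m-R}$ for $i<R$.
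\end{proof}

Put $\theta_R(m)=(2m)^{-R/(m-R)}$. For fixed $R$, it tends to $1$ as $m\to\infty$.

\begin{lemma}\label{Quotient}
Let $\cE$ be a bundle of rank at most $R$ on $X$ with Chern roots $\beta_i$. Suppose that $\cE(D)$ is nef and $\Real\beta_i\ge\lambda>-D$ for all $i$. Let $W\to X$ be a morphism from a projective variety of dimension $m>R$, and let $L$ be a quotient line bundle of the pullback of $\cE$. Then, on $W$,
\[
(L+DH)H^{m-1}\ge\theta_R(m)(\lambda+D)H^m .
\]
\end{lemma}

\begin{proof}
Put $u_j=(L+DH)^jH^{m-j}\ge0$. We may assume $u_0>0$ and $\sigma:=u_1/u_0\le\lambda+D$. The Khovanskii--Teissier inequalities \cite[Section 1.6]{Laz} give $u_j\le u_0\sigma^j$. The relation $\prod(L-\beta_iH)=0$ shows that the $u_j$ satisfy the recurrence with roots $\beta_i+D$. Lemma \ref{Turan} now gives $1\le(2m)^R(\sigma/(\lambda+D))^{m-R}$.
\end{proof}

Suppose that $r=c$ or $\mu_r<\mu_{r+1}$. Let $Q_r$ be the torsion-free quotient of $N$ of rank $r$ given by the Harder--Narasimhan filtration, and put $e_r=\mu_1+\cdots+\mu_r$. Then $\det Q_r=\cO_X(e_r)$, and we obtain a map $\wedge^rN\to\cO_X(e_r)$.

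The zero scheme $B_r$ of this map has codimension at least $2$, and $Q_r$ is locally free away from $B_r$. On the blow-up of $B_r$, the line bundle $L_r=e_rH-(\text{exceptional divisor})$ is a quotient of the pullback of $\wedge^rN$, and $L_rH^{d-1}=e_rH^d$.

\begin{proof}[Proof of Theorem \ref{Roots}]
Put $a_i=|\alpha_i|$. By Lemma \ref{Sector}, the Chern roots of $\wedge^rN$ have real part at least $(1-o(1))(a_1+\cdots+a_r)$. Applying Lemma \ref{Quotient} to $L_r$ with $D=0$, we get
\[
a_1+\cdots+a_r\le(1+o(1))(\mu_1+\cdots+\mu_r)
\]
whenever $r=c$ or $\mu_r<\mu_{r+1}$. Multiply this by $1/\mu_r-1/\mu_{r+1}$, where $1/\mu_{c+1}=0$, and sum over $r$. With $y_i=a_i/\mu_i$, the result is $\sum y_i\le c+o(1)$.

On the other hand, $\prod y_i\ge1$ by Lemma \ref{Degree}. Hence $\sum(y_i-1-\log y_i)\le o(1)$. Every term is nonnegative, so $y_i=1+o(1)$. Lemma \ref{Sector} finishes the proof.
\end{proof}

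Next we examine the gaps between slopes. Part (2) below is the only place in the paper where a bound on the degree is used.

\begin{prop}\label{Gap}
Given $c$ and $\ve>0$, there is $\delta>0$ such that the following hold for large $n$. Suppose that $\mu_{r+1}\ge(1+\ve)\mu_r$.
\begin{enumerate}
\item If $Q_r$ is locally free, then its Chern roots are $\alpha_1,\dots,\alpha_r$.
\item If $\deg X\le\exp(\delta n)$, then $Q_r$ is locally free.
\end{enumerate}
\end{prop}

\begin{proof}
Write $e=e_r$, $R=\binom cr$ and $\alpha=\alpha_1+\cdots+\alpha_r$. If $I\ne\{1,\dots,r\}$ is a set of $r$ indices, then $\sum_{i\in I}\mu_i\ge e+\ve\mu_r\ge(1+\ve/c)e$. By Theorem \ref{Roots},
\begin{equation}\label{sep}
\Real\sum_{i\in I}\alpha_i\ge\Bigl(1+\frac{\ve}{2c}\Bigr)e .
\end{equation}

(1) The Chern roots of $Q_r$ are $r$ of the Chern roots of $N$, and their sum is $e$. So \eqref{sep} determines them.

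(2) Suppose that $B_r\ne\emptyset$, and let $b$ be its codimension. Then $2\le b\le R$. Put $p_j=L_r^jH^{d-j}/\deg X$. As before, $0\le p_j\le e^j$, and $p_j=e^j$ for $j<b$. A general linear section of $X$ of dimension $b$ meets $B_r$ in a nonempty finite scheme, and $(e^b-p_b)\deg X$ is the sum of the Samuel multiplicities of its ideal. Thus
\begin{equation}\label{integer}
e^b-p_b\ge1/\deg X .
\end{equation}

The $p_j$ satisfy the recurrence whose roots are the Chern roots of $\wedge^rN$. Therefore the numbers $u_j=p_{j+1}-\alpha p_j$ satisfy the recurrence whose roots are the sums in \eqref{sep}. Also $|u_j|\le3e^{j+1}$. For $j<R$, apply Lemma \ref{Turan} to $u_j,\dots,u_{d-1}$. For some $\eta=\eta(c,\ve)>0$ and large $n$, it gives
\[
|u_j|\le3e^{j+1}(2d)^R\Bigl(1+\frac{\ve}{2c}\Bigr)^{-(d-2R)}\le e^{j+1}\exp(-\eta n).
\]
Hence $e^b-p_b=e^{b-1}u_0-u_{b-1}\le2e^b\exp(-\eta n)$. By Lemma \ref{Degree}, $e\le c\deg X$. So \eqref{integer} gives $\exp(\eta n)\le2c^R(\deg X)^{R+1}$. This is false for large $n$ if $\delta=\eta/2^{c+1}$.
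\end{proof}

\section{A vanishing theorem from numerical positivity}

The aim of this section is to kill the obstructions to extending $N$. We begin with a general vanishing theorem whose hypothesis involves only subvarieties of one fixed dimension.

\begin{thm}\label{Vanishing}
Let $T$ be a smooth projective variety of dimension $m$. Let $L$ be an ample and $H$ a nef real divisor class on $T$. Suppose that, for some $\sigma>0$ and $M\ge1$,
\[
LH^{M-1}\cdot W\ge\sigma H^M\cdot W
\]
for every subvariety $W\subset T$ of dimension $M$. If $\cL$ is a line bundle with $c_1(\cL)=L-uH$ and $0\le u<\sigma$, then
\[
H^q(T,\Omega_T^p\otimes\cL^{-1})=0\qquad\text{for}\quad p+q+M<\Bigl(1-\frac u\sigma\Bigr)\frac m2 .
\]
\end{thm}

We use the following case of Chen's theorem, in which his auxiliary function is a nonnegative constant. See also \cite{DP}.

\begin{thm}[{\cite[Theorem 1.11 of the arXiv version]{Ch}}]\label{Chen}
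Let $\omega_0$ and $\chi$ be K\"ahler forms on a compact complex manifold of dimension $m$, and let $C,\eta>0$. Suppose that
\[
w\int_W\chi\wedge\omega_0^{w-1}\le\bigl(C-(m-w)\eta\bigr)\int_W\omega_0^w
\]
for every subvariety $W$ of dimension $w$, where $1\le w\le m$. Then there is a K\"ahler form $\omega$ cohomologous to $\omega_0$ with $\tr_\omega\chi\le C$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Vanishing}]
After rescaling $H$, we may assume $\sigma=1$. Put
\[
v=1+u,\quad \eta=\frac1{4m},\quad L'=(1+v\eta)L,\quad \omega_0=L'+H,\quad \chi=H+\eta L .
\]
The classes $\omega_0$ and $\chi$ are ample, and $\omega_0-v\chi=c_1(\cL)$.

Let $W$ be a subvariety of dimension $w$, and put $b_k=\binom wkL'^{\,w-k}H^k\cdot W$. For $M-1\le k<w$, the class $L'^{\,w-k-1}H^{k+1-M}\cdot W$ is a limit of effective $M$-cycles. So the hypothesis gives $(k+1)b_{k+1}\le(w-k)b_k$. Consequently
\[
\sum kb_k\le(M-1)\sum b_k+\sum(w-k)b_k .
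\]
Now $\sum b_k=\omega_0^w\cdot W$ and $\sum kb_k=wH\omega_0^{w-1}\cdot W$. With $C=(m+M)/2$, it follows that
\[
w\chi\omega_0^{w-1}\cdot W\le\Bigl(\frac{w+M-1}2+w\eta\Bigr)\omega_0^w\cdot W\le\Bigl(C-\frac14\Bigr)\omega_0^w\cdot W .
\]
By Theorem \ref{Chen}, these classes contain K\"ahler forms $\omega$ and $\chi$ with $\tr_\omega\chi\le C$.

Choose a metric on $\cL$ with Chern form $\omega-v\chi$. Let $t_1,\dots,t_m>0$ be the eigenvalues of $\chi$ with respect to $\omega$. Up to a positive constant, the curvature term of the Bochner--Kodaira--Nakano identity \cite[Chapter VII]{De} on $\cL$-valued $(p',q')$-forms has the eigenvalues
\[
p'+q'-m-v\Bigl(\sum_{i\in I}t_i+\sum_{i\in J}t_i-\sum_{i=1}^mt_i\Bigr),\qquad |I|=p',\ |J|=q'.
\]
They are at least $p'+q'-m-vC$. Hence $H^{q'}(T,\Omega_T^{p'}\otimes\cL)=0$ for $p'+q'>m+vC$. Since $m-vC\ge(1-u)m/2-M$, Serre duality gives the assertion.
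\end{proof}

We return to $X$, and fix $\ve$ with $0<\ve<1$.

\begin{defn}\label{Adm}
A sequence $0=r_0<r_1<\cdots<r_l=c$ is \textit{admissible} if
\begin{enumerate}
\item $\mu_{r_i}\le(2-\ve)\mu_{r_{i-1}+1}$ for $1\le i\le l$;
\item $\mu_{r_i+1}\ge(1+\ve)\mu_{r_i}$ and $Q_{r_i}$ is locally free for $1\le i<l$.
\end{enumerate}
In this case we put $N_i=\ker(Q_{r_i}\to Q_{r_{i-1}})$ and $\nu_i=\mu_{r_{i-1}+1}$, where $Q_0=0$.
\end{defn}

The $N_i$ are vector bundles, $\nu_1\le\cdots\le\nu_l$, and $0<c_1(N_i)/H\le2c\nu_i$. By Theorem \ref{Roots} and Proposition \ref{Gap}(1), for large $n$ every Chern root $\beta$ of $N_i$ satisfies
\begin{equation}\label{range}
(1-\ve/8)\nu_i\le\Real\beta\le(2-\ve/2)\nu_i .
\end{equation}

The bundle $N_i\otimes\det Q_{r_{i-1}}$ is a quotient of $\wedge^{r_{i-1}+1}N$, so $N_i(c\nu_i)$ is nef. Moreover $N_i^*\cong\wedge^{\rank N_i-1}N_i\otimes(\det N_i)^{-1}$. Therefore, with $K=2c^2$,
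\begin{equation}\label{nef}
N_i(K\nu_i)\text{ and }N_i^*(K\nu_i)\text{ are nef.}
\end{equation}

\begin{prop}\label{Obstruction}
Let $n$ be large, and fix an admissible sequence. Let $1\le j\le l$ and $h\le c+1$. Let $i_1,\dots,i_h\ge j$ and $k_1,\dots,k_h\ge1$, with $\sum k_t\ge2$. Then
\[
H^q\bigl(X,\;N_j\otimes S^{k_1}N_{i_1}^*\otimes\cdots\otimes S^{k_h}N_{i_h}^*\bigr)=0\qquad\text{for }q\le2 .
\]
\end{prop}

\begin{proof}
Put $\kappa=\sum k_t\nu_{i_t}$, so that $\kappa\ge2\nu_j$. Call an index $t\ge 1$ \textit{big} if $k_t\ge32c/\ve$, and \textit{small} otherwise. Put
\[
\cE_0=N_j^*\otimes\bigotimes_{t\text{ small}}S^{k_t}N_{i_t},\qquad m_0=1 .
\]
For big $t$, put $\cE_t=N_{i_t}$ and $m_t=k_t+\rank\cE_t\le2k_t$. The ranks of all these bundles are bounded by some $R=R(c,\ve)$.

Let $T$ be the fiber product over $X$ of $\PP(\cE_0)$ and the $\PP(\cE_t)$ for big $t$. Below, sums involving $m_t$ run over $0$ and the big indices. Put $\Xi=\sum m_t\xi_t$, and define $g$ by $gH=\sum_{t\text{ big}}c_1(\cE_t)$. Then $0\le g\le\ve\kappa/16$. Let $\cL=\cO_T(\Xi-gH)$.

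We use the two standard identifications of Griffiths and Le Potier. For a projective bundle $\pi\colon\PP(\cE)\to Z$ over a smooth variety, with $\rank\cE=\rho$, they read
\[
R\pi_*\bigl(\cO(-k-\rho)\otimes\det\cE\bigr)=S^k\cE^*[1-\rho],\qquad
R\pi_*\bigl(\Omega_{\PP(\cE)}^{\rho-1}(-1)\bigr)=\cE^*[1-\rho].
\]
They show that the group in the statement is
\begin{equation}\label{group}
H^{q+f}\bigl(T,\Omega_T^{p}\otimes\cL^{-1}\bigr),\qquad f=\dim T-d,\quad p=\rank\cE_0-1 .
\end{equation}
Both $f$ and $p$ are bounded in terms of $c$ and $\ve$.

Put $\kappa_0=\sum_{t\text{ small}}k_t\nu_{i_t}$ and
\[
D_0=K(\nu_j+\kappa_0),\qquad \lambda_0=(1-\ve/8)\kappa_0-(2-\ve/2)\nu_j .
\]
For big $t$, put $D_t=K\nu_{i_t}$ and $\lambda_t=(1-\ve/8)\nu_{i_t}$. By \eqref{range} and \eqref{nef}, each $\cE_t(D_t)$ is nef, and the Chern roots of $\cE_t$ have real part at least $\lambda_t$. We have $|\lambda_t|<D_t$, and
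\[
\sum m_tD_t\le\tfrac52K\kappa,\qquad
\sum m_t\lambda_t\ge(1-\ve/8)\kappa-(2-\ve/2)\nu_j\ge\ve\kappa/8 .
\]
The first inequality shows that $L=\Xi+3K\kappa H$ is ample.

Choose $M=M(c,\ve)>R$ with $5K(1-\theta_R(M))\le\ve/32$. Let $W\subset T$ be a subvariety of dimension $M$. Applying Lemma \ref{Quotient} to each $\xi_t$ and summing, we obtain
\begin{align*}
\Xi H^{M-1}\cdot W&\ge\Bigl(\sum m_t\lambda_t-(1-\theta_R(M))\sum m_t(\lambda_t+D_t)\Bigr)H^M\cdot W\\
&\ge\frac{3\ve\kappa}{32}\,H^M\cdot W .
\end{align*}
So Theorem \ref{Vanishing} applies with $\sigma=(3K+3\ve/32)\kappa$ and $u=3K\kappa+g$. Here
\[
1-\frac u\sigma\ge\frac{\ve}{32(3K+1)},
\]
independently of the $k_t$ and the $\nu_i$. Hence \eqref{group} vanishes for $q\le2$ once $n$ is large.
\end{proof}

\section{Construction of the vector bundles}

In this section we prove the following theorem, which contains Theorems \ref{A} and \ref{B}.

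\begin{thm}\label{Main}
Let $n$ be large, and suppose that $X$ has an admissible sequence. Then there are a Zariski open set $U\subset\PP^n$, smooth closed subvarieties $U=X_0\supset\cdots\supset X_l=X$, and vector bundles $E_j$ on $X_{j-1}$, such that $E_j|_X\cong N_j$ and $X_j$ is the zero scheme of a section of $E_j$.
\end{thm}

Recall that a variety $T$ and a closed subset $\Delta$ satisfy the \textit{effective Lefschetz condition} if the following hold:
\begin{enumerate}
\item every vector bundle on the formal completion of $T$ along $\Delta$ comes from a vector bundle on a Zariski neighborhood of $\Delta$;
\item every formal section of such a bundle comes from a section on a possibly smaller neighborhood.
\end{enumerate}

\begin{thm}[Faltings \cite{F1,F2}]\label{Faltings}
Let $T$ be an irreducible projective variety, and let $\Delta$ be its intersection with $k$ hyperplanes, possibly of excess dimension. If $T$ is smooth along $\Delta$ and $\dim T\ge k+3$, then $(T,\Delta)$ satisfies the effective Lefschetz condition.
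\end{thm}

The algebraization statement is also the proposition ``Algebraization for ideals with few generators'' of \cite{St}, applied to the cone over $T$. We pass from linear sections to $X$ by the familiar reduction to the diagonal.

\begin{lemma}\label{Leff}
Let $Y\subset\PP^n$ be a smooth irreducible locally closed subvariety containing $X$. Then $(Y,X)$ satisfies the effective Lefschetz condition, provided $n\ge3c+3$.
\end{lemma}

\begin{proof}
Let $J_k\subset\PP^{(k+1)(n+1)-1}$ be the join of $k$ copies of $X$ and the closure of $Y$. It is irreducible of dimension $k(d+1)+\dim Y$. The diagonal $\Delta_k\cong X$ is cut out of $J_k$ by $k(n+1)$ hyperplanes.

Let $J_k^\circ$ be the open set where all $k+1$ components are nonzero and the last one lies over $Y$. It contains $\Delta_k$ and is smooth over $Y$, and it is the $k$-fold fiber power of $J_1^\circ$ over $Y$. Write $\pi\colon J_1^\circ\to Y$ for the projection. Since $\dim J_k-k(n+1)=\dim Y-kc$, Theorem \ref{Faltings} applies for $k=1,2$. Hats will denote completions along $X$ or $\Delta_k$.

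Let $\cF$ be a vector bundle on $\widehat Y$. Then $\pi^*\cF$ is the completion of a bundle $\cG$ on a neighborhood $W\subset J_1^\circ$ of $\Delta_1$. The two pullbacks of $\cG$ to $W\times_YW$ are canonically isomorphic on $\widehat J_2$, and hence on a neighborhood of $\Delta_2$. A closed subset of $J_2$ missing $\Delta_2$ has dimension less than $2(n+1)$, and so has codimension at least $2$. Thus the isomorphism extends over the smooth variety $W\times_YW$. It satisfies the cocycle condition, since it does so on $\widehat J_3$ and $J_3^\circ$ is integral.

By descent, $\cG=\pi^*\cF'$ for a bundle $\cF'$ on the open set $\pi(W)\supset X$. The resulting isomorphism $\pi^*\widehat{\cF'}\cong\pi^*\cF$ respects the descent data on $\widehat J_2$. Since $\pi$ is smooth and $\Delta_1\cong X$, the map $\widehat J_1\to\widehat Y$ has local sections. Pulling back along them gives $\widehat{\cF'}\cong\cF$.

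Similarly, the pullback to $\widehat J_1$ of a formal section of $\cF'$ is algebraic near $\Delta_1$. Its two further pullbacks agree on $\widehat J_2$, so it descends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that we have constructed a smooth irreducible locally closed subvariety $Y=X_{j-1}$ containing $X$, with $N_{X/Y}=\ker(N\to Q_{r_{j-1}})$. For $j=1$ we take $Y=\PP^n$. Let $\cJ$ be the ideal of $X$ in $Y$, and put $V=\cJ/\cJ^2$. Then $V$ has a filtration by subbundles with quotients $N_j^*,\dots,N_l^*$, in which $N_j^*$ is a subbundle of $V$. Accordingly, $\cJ^k/\cJ^{k+1}=S^kV$ is filtered by the bundles $\bigotimes_{i\ge j}S^{k_i}N_i^*$ with $\sum k_i=k$. Proposition \ref{Obstruction} gives
\begin{align*}
H^2(X,N_j\otimes N_j^*\otimes S^kV)&=0\quad\text{for }k\ge1,\\
H^1(X,N_j\otimes S^kV)&=0\quad\text{for }k\ge2 .
\end{align*}

The first groups contain the obstructions to extending $N_j$ over the successive infinitesimal neighborhoods of $X$ in $Y$. So $N_j$ extends to a bundle $\widehat E_j$ on $\widehat Y$.

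The inclusion $N_j^*\subset V$ is a section of $\widehat E_j\otimes\cJ/\cJ^2$. The second groups contain the obstructions to lifting it from $\widehat E_j\otimes\cJ/\cJ^k$ to $\widehat E_j\otimes\cJ/\cJ^{k+1}$. So it lifts to a formal section $\widehat s_j$ of $\widehat E_j$ vanishing on $X$.

By Lemma \ref{Leff}, the pair $(\widehat E_j,\widehat s_j)$ comes from a pair $(E_j,s_j)$ on a neighborhood of $X$ in $Y$. As $N_j^*\subset V$ is a subbundle, the local components of $s_j$ are part of a minimal system of generators of $\cJ$ at each point of $X$. Hence, near $X$, the zero scheme $X_j$ of $s_j$ is smooth of codimension $\rank N_j$ in $Y$, and $N_{X/X_j}=\ker(N\to Q_{r_j})$. This completes the inductive step.

For $j=l$ the normal bundle is zero, so $X_l$ equals $X$ near $X$. Finally, we remove from $\PP^n$ a closed set disjoint from $X$, so that all the assertions hold on the remaining open set $U$.
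\end{proof}

\begin{proof}[Proofs of Theorems \ref{A} and \ref{B}]
For Theorem \ref{A}, we may assume $\ve<1$. Then the sequence $0<c$ is admissible.

For Theorem \ref{B}, choose $\ve$ with $(1+\ve)^c\le2-\ve$. Let $r_1,\dots,r_{l-1}$ be all the indices $r$ with $\mu_{r+1}\ge(1+\ve)\mu_r$. Condition (1) of Definition \ref{Adm} holds by the choice of $\ve$, and condition (2) holds by Proposition \ref{Gap}(2).

In both cases Theorem \ref{Main} applies.
\end{proof}

\section{Complete intersections}

We now prove Theorem \ref{C}. We use the standard fact that $X$ is a complete intersection if a general linear section of positive dimension is one. Indeed, if a hyperplane section $X'$ is a complete intersection of positive dimension, then $H^1(\mathcal I_{X'}(t))=0$ for all $t$. This forces $H^1(\mathcal I_X(t))=0$ for all $t$, so the equations of $X'$ lift to generators of the ideal of $X$.

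\begin{proof}[Proof of Theorem \ref{C}]
In the situation of Theorem \ref{Main}, choose a general linear subspace $\Lambda=\PP^{n-c}\subset U$, and put $X_j'=X_j\cap\Lambda$. These are smooth projective varieties. Suppose that $X_{j-1}'$ is a complete intersection and that $E_j$ splits on it. By the Lefschetz theorem, the summands have the form $\cO(t)$, and their sections lift to $\Lambda$. So $X_j'$ is a complete intersection. If this happens for every $j$, then $X$ is a complete intersection. This proves (2), and also (a)$\Rightarrow$(b) in (1).

For (3), we may assume $\ve<1$. By Theorem \ref{Roots}, $\mu_{i+1}\ge(1+\ve/2)\mu_i$ for all $i<c$ when $n$ is large. By Proposition \ref{Gap}(2), the sequence $0<1<\cdots<c$ is admissible for $\ve/2$. Then every $E_j$ is a line bundle, and the preceding argument applies.

It remains to prove (b)$\Rightarrow$(a). Let $E$ be a bundle of rank $c$ on $\PP^n$, with $n$ large. Choose $t_0$ so that $E(t_0)$ and $E^*(t_0)$ are globally generated. For $t\gg0$, a general section of $E(t)$ vanishes on a smooth connected variety $X$ with $N=E(t)|_X$. The slopes of $N$ lie in $[t-t_0,t+t_0]$, so $\mu_c\le\lambda\mu_1$. By (b), $X$ is a complete intersection.

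Thus $N\cong F|_X$ for a split bundle $F$ on $\PP^n$. The obstructions to extending this isomorphism to the formal completion lie in the groups $H^1(X,N^*\otimes N\otimes S^kN^*)$. They vanish because $X$ is a complete intersection of dimension at least $2$. By Lemma \ref{Leff}, $E(t)\cong F$ on a neighborhood of $X$. Its complement has codimension at least $2$, so $E(t)\cong F$.
\end{proof}

\begin{exam}
Let $c=2$ and $\omega_X=\cO_X(\gamma-n-1)$. The Chern roots are the zeros of $z^2-\gamma z+\deg X$. By Theorem \ref{C}(3), for each $\ve>0$ there is $\delta'>0$ such that, for large $n$, the conditions
\[
\gamma^2\ge(4+\ve)\deg X\quad\text{and}\quad\deg X\le\exp(\delta' n)
\]
imply that $X$ is a complete intersection.
\end{exam}

\begin{exam}
The Chern roots are constant in smooth families of subvarieties of $\PP^n$. Let $d_1,\dots,d_c$ be positive integers with $d_{i+1}\ge(1+\ve)d_i$ and $d_1\cdots d_c\le\exp(\delta' n)$. For large $n$, every smooth specialization in $\PP^n$ of smooth complete intersections of type $(d_1,\dots,d_c)$ is again a complete intersection.
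\end{exam}

An affirmative answer to the following question would remove the degree bound from Theorem \ref{B} and from Theorem \ref{C}(2) and (3).

\begin{quest}
Fix $c$ and $\ve>0$, and let $n$ be large. If $\mu_{r+1}\ge(1+\ve)\mu_r$, is $Q_r$ always locally free?
\end{quest}

\begin{quest}
Does Theorem \ref{A} hold for singular locally complete intersection subschemes, or in positive characteristic?
\end{quest}

\end{document}
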